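# Parallel Repetition for the NPA Hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The NPA hierarchy is a sequence of semidefinite programs that bound the quantum value of a nonlocal game. Quantum strategies are now known to obey an exponential parallel repetition theorem, but the proofs manipulate actual quantum states and do not cover the pseudo-states over which the hierarchy optimizes. In this paper, we prove that for every two-player game of commuting-operator value below one, a single level of the hierarchy bounds the value of the $n$-fold repetition by $e^{-cn}$ for all $n$. We also prove the corresponding threshold theorem. Quantum parallel repetition therefore has sum-of-squares proofs of constant degree. We then show that the level must in general be raised: at every local level there is a game of value below one whose repetitions all have value at least $1/4$. In particular, almost quantum correlations do not satisfy parallel repetition.

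## 1 Introduction

A two-player game $G$ consists of finite question sets $X,Y$, finite answer sets $A,B$, a distribution $\mu$ on $X\times Y$, and a predicate $V(x,y,a,b)\in\{0,1\}$. Its *commuting-operator value* is
$$
\omega_{\rm co}(G):=\sup\ \sum_{x,y,a,b}\mu(x,y)V(x,y,a,b)\,\langle\psi,P_{xa}Q_{yb}\psi\rangle .
$$
Here $\psi$ is a unit vector, $(P_{xa})_a$ and $(Q_{yb})_b$ are the POVMs of Alice and Bob, and each $P_{xa}$ commutes with each $Q_{yb}$. The standard upper bounds on this value come from the Navascués–Pironio–Acín (NPA) hierarchy [NPA08, DLTW08], a sequence of semidefinite programs with values $\omega_1(G)\ge\omega_2(G)\ge\cdots\to\omega_{\rm co}(G)$. In our indexing, $\omega_1$ is the value under *almost quantum* correlations [NGHA15].

**Parallel repetition.** In the game $G^n$, the players receive $n$ independent pairs of questions and must win every coordinate. A parallel repetition theorem says that a value below one decays exponentially in $n$. Such theorems hold for classical players [Raz98] and for two no-signalling players [Hol09]. For entangled players, Yuen proved polynomial decay [Yue16], and exponential decay was obtained in 2026 [Ope26a].

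**Repetition inside the hierarchy.** These results leave two questions about the relaxations unanswered.

1. If $\omega_{\rm co}(G)<1$, does $\omega_k(G^n)$ decay exponentially for some $k$ that is independent of $n$?
2. Does $\omega_k(G)<1$ imply that $\omega_k(G^n)\to0$?

Convergence of the hierarchy does not help, since the level it provides depends on $n$. By duality, the first question asks whether quantum parallel repetition has sum-of-squares (SOS) proofs of bounded degree. It is a precise quantum form of a question of Braverman and Minzer [BM26], who ask whether all parallel repetition results can be proved by tensorizing Cauchy–Schwarz inequalities.

### 1.1 Our contributions

Our first contribution is a positive answer to the first question, for every two-player game and every question distribution (Theorem 4.1). If $v>\omega_{\rm co}(G)$, then at some fixed level the probability of winning $vn$ coordinates is at most $e^{-cn}$. The hypothesis $\omega_{\rm co}(G)<1$ in the first question is necessary, because $\omega_k(G^n)\ge\omega_{\rm co}(G)^n$. The level and the rate depend on $G$ and $v$, and our proof does not make them explicit.

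Our second contribution is a negative answer to the second question for every $k\ge1$ (Theorem 5.1). For almost quantum correlations, the counterexample has 16 questions and 4 answers per player.

**Prior work.** Four lines of work are closest to ours.

First, Feige and Lovász [FL92] proved a product theorem for a semidefinite relaxation that assigns one vector to each question-answer pair. Related arguments appear in [LM08], and they give parallel repetition for entangled XOR games and unique games [CSUU08, KRT10]. We know of no such theorem for general games at higher levels.

Second, the theorem of [Ope26a] has been sharpened in [Son26, Jai26] and extended to thresholds in [Ope26b]. These works treat finite-dimensional strategies and give explicit rates, which we do not improve. Their entropy and sampling arguments are not available for truncated moment matrices.

Third, the manuscript [Ant] proves exponential decay for entangled games by complex analysis. It bounds a polynomial on a segment, bounds it on a large disc by a spectral expansion, and interpolates between the two. Section 4 follows the same scheme, which appears there first. Its bound on the segment is the anchored repetition theorem of [BVY17], a statement about genuine entangled strategies. We replace that input by Theorem 3.1, whose bound tensorizes for pseudo-states. We also use two older ideas: revealing one question per coordinate [Raz98, Hol09], and obtaining signalling tests from duality [AFRV16].

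Fourth, for classical players the question in [BM26] is answered by a theorem of Gemini, presented in [Mit26]. That proof clones players and so relies on answers to different questions being jointly defined. On the negative side, repetition fails for three no-signalling players [HY19]. Our counterexample has two players.

## 2 Background

We discard questions of probability zero and write $x\sim y$ if $\mu(x,y)>0$. *Components* are those of this bipartite graph. Inner products are linear in the second argument.

**The hierarchy.** Let $\mathfrak A$ be the unital $*$-algebra generated by projective measurements $(P_{xa})_a$ and $(Q_{yb})_b$, subject to $P_{xa}Q_{yb}=Q_{yb}P_{xa}$. Let $\mathfrak A_k$ be the span of the words with at most $k$ factors $P$ and at most $k$ factors $Q$. A *level-$k$ pseudo-state* is a linear functional $L$ on $\mathfrak A_{2k}$ such that
$$
L(1)=1,\qquad L(q^*q)\ge0\quad\text{for all }q\in\mathfrak A_k .
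$$
It defines a correlation $p(a,b|x,y)=L(P_{xa}Q_{yb})$, and vectors $[q]$ with $\langle[q],[q']\rangle=L(q^*q')$. We let $\omega_k(G)$ be the maximum winning probability of such a correlation.

These are the *local* levels of [MBL+13]. The original hierarchy bounds the total length of a word. Its level $2k$ is at least as strong as our level $k$, so our upper bounds apply to it as well.

**The Haagerup norm.** Let $\mathcal E=\mathbb C^{Y\times B}$, with basis $e_{yb}$. We call its elements *letters*. A family $T=(T_{yb})$ of Hilbert space operators is *completely contractive* (c.c.) if
$$
\Big\|\sum_b D_b\otimes T_{yb}\Big\|\le1\quad\text{for all }y\text{ and all matrices with }\|D_b\|\le1 .
$$
POVMs are c.c. Conversely, if $T$ is c.c. and $\sum_bT_{yb}=I$, then $(T_{yb})_b$ is a POVM, because unital contractions on a $C^*$-algebra are positive. The c.c. property is preserved under multiplication by contractions, ultraproducts and weak operator limits.

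For a letter $t$ with scalar or matrix coefficients, put $T(t)=\sum t_{yb}\otimes T_{yb}$ and $\|t\|=\sup_T\|T(t)\|$. This makes $\mathcal E$ an operator space whose complete contractions are the c.c. families. A scalar letter satisfies $\|t\|\le\sum_y\max_b|t_{yb}|$.

We call the $k$ factors of $\mathcal E^{\otimes k}$ *slots*. Define $t(T^1,\dots,T^k)$ by extending $t_1\otimes\cdots\otimes t_k\mapsto T^k(t_k)\cdots T^1(t_1)$ linearly, and write $t(T)$ when all $k$ families equal $T$. Let $N(t)$ be the supremum of $\|t(T^1,\dots,T^k)\|$ over c.c. families. The following theorem identifies $N$ with the Haagerup tensor norm.

**Theorem 2.1** ([CS87, PS87]; see [Pis03, Chapter 5]). *The function $N$ is a norm, with the following properties.*

*(i) $N(t)$ is the infimum of $\prod_j\|t^j\|$ over matrix-valued letters $t^1,\dots,t^k$ such that the coefficient of $e_{w_1}\otimes\cdots\otimes e_{w_k}$ in $t$ is the $1\times1$ matrix $t^k_{w_k}\cdots t^1_{w_1}$.*

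*(ii) Every linear functional $\varphi$ on $\mathcal E^{\otimes k}$ has the form $\varphi(t)=\langle\xi',t(T^1,\dots,T^k)\xi\rangle$ with c.c. families $T^j$ and $\|\xi\|^2=\|\xi'\|^2=N^*(\varphi)$, where $N^*$ is the dual norm.*

The letter space of $G^n$ is $\mathcal E^{\otimes n}$. For $t_1,\dots,t_n\in\mathcal E^{\otimes k}$, let $t_1\boxtimes\cdots\boxtimes t_n\in(\mathcal E^{\otimes n})^{\otimes k}$ be their tensor product, regrouped by slot.

**Lemma 2.2.** *If $T$ is a c.c. family indexed by $Y^n\times B^n$, then $\|(t_1\boxtimes\cdots\boxtimes t_n)(T)\|\le\prod_iN(t_i)$.*

*Proof.* Factor each $t_i$ as in Theorem 2.1(i). The operator is then the product over $j$ of $T(t_1^j\otimes\cdots\otimes t_n^j)$. It suffices to show that $\|T(s_1\otimes\cdots\otimes s_n)\|\le1$ for matrix-valued letters of norm at most one. After padding with zeros, we may take their coefficients to be square.

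For $(y',b')\in Y^{n-1}\times B^{n-1}$, put $T'_{y'b'}=\sum_{y,b}(s_n)_{yb}\otimes T_{(y',y),(b',b)}$. Fix $y'$ and contractions $D_{b'}$. The family $\big(\sum_{b'}D_{b'}\otimes T_{(y',y),(b',b)}\big)_{y,b}$ is c.c. Its value at $s_n$ is $\sum_{b'}D_{b'}\otimes T'_{y'b'}$, up to the order of the tensor factors. Hence $T'$ is c.c., and we conclude by induction on $n$. ∎

## 3 A Signalling Test for the Base Game

This section concerns a single copy of $G$. We turn the inequality $\omega_{\rm co}(G)<v\le1$ into a bound in the norm $N$, which Lemma 2.2 can then tensorize.

Define the letters
$$
\mathbf 1_y=\sum_be_{yb},\qquad u_x=\sum_y\mu(y|x)\mathbf 1_y,\qquad s_{xa}=\sum_{y,b}\mu(y|x)V(x,y,a,b)\,e_{yb}.
$$
Each has norm at most one. For $\lambda\in[0,1]$, put $f_{xa}=u_x+\lambda(s_{xa}-vu_x)$. This letter has coefficients $\mu(y|x)(1+\lambda(V-v))\ge0$ and norm at most two.

A *test* is an array $Z=(Z_{xa})$ of elements of $\mathcal E^{\otimes k}$, with norm
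$$
\|Z\|=\sum_x\max_aN(Z_{xa}).
$$
Let $W^\lambda$ be the test $W^\lambda_{xa}=\mu(x)f_{xa}^{\otimes k}$. A *signalling test* is a test of the form
$$
g_{xa}=\sum_y\mu(x,y)\,d_{xy},\qquad\text{where}\quad\sum_x\mu(x|y)\,d_{xy}=0\ \text{ for all }y. \tag{1}
$$

**Theorem 3.1.** *Let $\omega_{\rm co}(G)<v\le1$. There exist $k\ge1$, $\lambda\in(0,1]$ and a signalling test $g$ such that $\|W^\lambda+g\|<1$.*

We argue by duality. A functional on tests is an array $\varphi=(\varphi_{xa})$, and its norm is $\max_x\sum_aN^*(\varphi_{xa})$. It annihilates all signalling tests exactly when $\sum_a\varphi_{xa}=\sum_a\varphi_{x'a}$ for all $x,x'$ with a common neighbour. Call $\varphi$ *admissible* if it has this property and has norm at most one. The *score* of slot $j$ is
$$
\operatorname{Re}\sum_{x,a}\mu(x)\,\varphi_{xa}\big(u_x^{\otimes(j-1)}\otimes s_{xa}\otimes u_x^{\otimes(k-j)}\big).
$$
An admissible functional may use different operators in different slots, and these need not be self-adjoint. The next lemma shows that this freedom helps in only boundedly many slots.

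**Lemma 3.2.** *Let $v'>\omega_{\rm co}(G)$. There is an integer $r$ such that, for every $k$, every admissible $\varphi$ with $\varphi(W^0)=1$ has fewer than $r$ slots of score at least $v'$.*

*Proof.* We use two facts about Hilbert spaces.

(a) If a convex combination, with positive weights, of vectors of norm at most $\rho$ has norm $\rho$, then the vectors coincide.

(b) If $C$ is a contraction and $\|C\xi\|=\|\xi\|$, then $C^*C\xi=\xi$.

[Saturation]: Represent each $\varphi_{xa}$ as in Theorem 2.1(ii), with vectors $\xi^0,\xi'$ and families $T^j$. All of these depend on $(x,a)$, which we usually suppress. Put $\xi^j=T^j(u_x)\xi^{j-1}$. Then
$$
1=\varphi(W^0)=\sum_{x,a}\mu(x)\langle\xi',\xi^k\rangle\le\sum_{x,a}\mu(x)\|\xi^0\|^2\le1 .
$$
So $\sum_a\|\xi^0\|^2=1$ for each $x$, the vectors $\xi^0,\dots,\xi^k$ have equal norms, and $\xi^k=\xi'$. We claim that
$$
T^j(\mathbf 1_y)\xi^{j-1}=\xi^j\quad\text{for all }j,\ a,\text{ and all }y\text{ in the component of }x. \tag{2}
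$$
Let $Y_x$ be the set of $y$ for which this identity holds for all $j$ and $a$. By (a), $Y_x$ contains the neighbours of $x$.

Suppose that $x,x'$ have a common neighbour $y_0$, and let $y\in Y_x$. Put $u=(\mathbf 1_{y_0}+\mathbf 1_y)/2$. Then $\sum_a\varphi_{x'a}(u^{\otimes k})=\sum_a\varphi_{xa}(u^{\otimes k})=1$. Hence, in the representation of each $\varphi_{x'a}$, the vectors $\tilde\xi^j=T^j(u)\cdots T^1(u)\xi^0$ all have norm $\|\xi^0\|$. By (a),
$$
T^j(\mathbf 1_y)\tilde\xi^{j-1}=T^j(\mathbf 1_{y_0})\tilde\xi^{j-1}=\tilde\xi^j .
$$
Since $y_0\in Y_{x'}$, induction gives $\tilde\xi^j=\xi^j$, and so $y\in Y_{x'}$. Thus $Y_x$ is constant on components, which proves (2).

Let $\bar e$ be the uniform average of the $\mathbf 1_y$ over the component of $x$. By (2) and (b), both $T^j(u_x)^*$ and $T^j(\bar e)^*$ send $\xi^j$ to $\xi^{j-1}$. The score of slot $j$ therefore equals
$$
\operatorname{Re}\sum_{x,a}\mu(x)\langle\xi^j,T^j(s_{xa})\xi^{j-1}\rangle. \tag{3}
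$$
Admissibility, applied to $t\otimes\bar e^{\otimes(k-j)}$, shows that for every $t\in\mathcal E^{\otimes j}$,
$$
\sum_a\langle\xi^j,t(T^1,\dots,T^j)\xi^0\rangle\quad\text{depends only on the component of }x. \tag{4}
$$

[Passing to an infinite chain]: Suppose that the lemma is false. For each $r$, choose a functional with slots $j_1<\dots<j_r$ of score at least $v'$, and set $j_0=0$. Keep only the vectors $\xi^{j_i}$ and the c.c. families
$$
T^{j_i}(\cdot)\,T^{j_i-1}(\bar e)\cdots T^{j_{i-1}+1}(\bar e).
$$
This chain of length $r$ satisfies (2) and (4), and each of its expressions (3) is at least $v'$.

Now take ultraproducts over $r$. For each $(x,a)$ we obtain a Hilbert space $H$, c.c. families $T^1,T^2,\dots$, and vectors $\xi^0,\xi^1,\dots$ of equal norm. They satisfy (2), (4) and $\sum_a\|\xi^0\|^2=1$, and (3) is at least $v'$ for every $j$.

[Constructing Bob's measurements]: Fix $(x,a)$. Put $C_{j,i}=T^j(\bar e)\cdots T^{i+1}(\bar e)$, with $C_{i,i}=I$. For a finitely supported sequence $(h_i)$ in $H$, the norm of $\sum_iC_{j,i}h_i$ is eventually non-increasing in $j$. Its limit is a Hilbert seminorm. Let $K$ be the resulting Hilbert space, and let $\iota_i:H\to K$ be the canonical contractions. Then $\iota_jC_{j,i}=\iota_i$, and the ranges of the $\iota_i$ have dense union.

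For fixed $i$ and $h$, we have
$$
\|\iota_j^*\iota_ih\|\le\|\iota_ih\|,\qquad\|C_{j,i}h\|\to\|\iota_ih\|,\qquad\langle\iota_j^*\iota_ih,C_{j,i}h\rangle=\|\iota_ih\|^2 .
$$
It follows that $\|\iota_j^*\iota_ih-C_{j,i}h\|\to0$ as $j\to\infty$.

Let $\operatorname{Lim}$ denote the limit along a fixed nonprincipal ultrafilter, the same for all $(x,a)$. Define a c.c. family on $K$ by the weak operator limit $R(t)=\operatorname{Lim}_j\iota_jT^j(t)\iota_{j-1}^*$. By the preceding convergence,
$$
R(t)\,\iota_ih=\operatorname{Lim}_j\ \iota_jT^j(t)\,C_{j-1,i}h\quad\text{weakly}. \tag{5}
$$
Taking $t=\bar e$ gives $R(\bar e)=I$. By (a), $R(\mathbf 1_y)=I$ for every $y$ in the component. Hence $(R_{yb})_b$ is a POVM for each such $y$.

Put $\Omega=\iota_0\xi^0$. Then $\|\Omega\|=\|\xi^0\|$, and (b) gives $\langle\Omega,\iota_jh\rangle=\langle\xi^j,h\rangle$. Bounded operators are weakly continuous, so we may iterate (5):
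$$
\langle\Omega,R(t_m)\cdots R(t_1)\Omega\rangle
=\operatorname{Lim}_{j_1}\cdots\operatorname{Lim}_{j_m}\big\langle\xi^{j_m},\,T^{j_m}(t_m)\,C_{j_m-1,j_{m-1}}\cdots T^{j_1}(t_1)\,\xi^{j_1-1}\big\rangle. \tag{6}
$$
By (4), the sum of (6) over $a$ depends only on the component of $x$.

[Constructing Alice's measurements]: This is the usual Radon–Nikodym step, as in [NCPV12]. Fix a component. For $x$ in it, consider the POVMs $R^x_{yb}=\bigoplus_aR^{xa}_{yb}$ and the unit vector $\Omega_x=\bigoplus_a\Omega_{xa}$. Their moments do not depend on $x$, so the cyclic representations they generate are unitarily equivalent. Thus there are POVMs $Q_{yb}$ on a Hilbert space, a unit vector $\psi$, and isometries $J_x$ such that
$$
J_x\psi=\Omega_x,\qquad J_xQ_{yb}=R^x_{yb}J_x .
$$
Let $\Pi_a$ be the projection onto the summand $a$, and put $P_{xa}=J_x^*\Pi_aJ_x$. These are POVMs. Taking adjoints gives $Q_{yb}J_x^*=J_x^*R^x_{yb}$, so $P_{xa}$ commutes with $Q_{yb}$. Moreover,
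$$
\langle\psi,P_{xa}Q_{yb}\psi\rangle=\langle\Omega_{xa},R^{xa}_{yb}\Omega_{xa}\rangle .
$$
The tensor product of these strategies over all components is a commuting strategy for $G$. By (6) with $m=1$, its value is the limit of (3), which is at least $v'$. This contradicts $v'>\omega_{\rm co}(G)$. ∎

*Proof of Theorem 3.1.* Choose $v'\in(\omega_{\rm co}(G),v)$, take $r$ from Lemma 3.2, and fix $k>r/(v-v')$. Write $W^\lambda=W^0+\lambda W'+O(\lambda^2)$.

Every score is at most one. So if $\varphi$ is admissible and $\varphi(W^0)=1$, then
$$
\operatorname{Re}\varphi(W')=(\text{sum of the scores})-kv\le r+kv'-kv<0. \tag{7}
$$
Suppose that there are admissible $\varphi_\lambda$ with $\operatorname{Re}\varphi_\lambda(W^\lambda)\ge1$ along a sequence $\lambda\downarrow0$. Since $\|W^0\|\le1$, this forces $\operatorname{Re}\varphi_\lambda(W')\ge-O(\lambda)$. The admissible functionals form a compact set. Any limit point $\varphi$ satisfies $\varphi(W^0)=1$ and $\operatorname{Re}\varphi(W')\ge0$, contrary to (7).

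Hence, for some $\lambda>0$, the maximum of $\operatorname{Re}\varphi(W^\lambda)$ over admissible $\varphi$ is below one. By the Hahn–Banach theorem, this maximum is the distance from $W^\lambda$ to the subspace of signalling tests. ∎

## 4 Decay Analysis

We now prove our main result.

**Theorem 4.1.** *Let $G$ be a two-player game, and let $\omega_{\rm co}(G)<v\le1$. There exist $k\ge1$ and $c>0$ such that, for every $n$, every level-$k$ pseudo-state for $G^n$ satisfies*
$$
\Pr[\text{at least }vn\text{ coordinates are won}]\le e^{-cn}.
$$
*In particular, if $\omega_{\rm co}(G)<1$, then $\omega_k(G^n)\le e^{-cn}$ for all $n$.*

The proof inserts the test $W^\lambda+\zeta g$ into a small random fraction $\delta$ of the coordinates, and studies the result as a polynomial in $\zeta$. Its value at $0$ controls the winning probability, and near $1$ it is exponentially small. Because Bob cannot see Alice's questions, it stays moderate on a disc of radius $\delta^{-1/2}$.

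To combine these estimates we use Hadamard's three-circles theorem. If $F$ is entire and $m(\rho)$ is the maximum of $|F|$ on the circle of radius $\rho$ about a fixed centre, then $\log m(\rho)$ is a convex function of $\log\rho$.

*Proof of Theorem 4.1.* Take $k,\lambda,g$ from Theorem 3.1, with $d_{xy}$ as in (1), and write $W=W^\lambda$. Choose $\gamma>0$ and $\rho\in(0,1/2]$ such that
$$
\|W+g\|\le1-2\gamma,\qquad\rho\|g\|\le\gamma .
$$
Put $M=\max_{x,y}N(d_{xy})$. We will fix $\delta\in(0,1/2]$ at the end, independently of $n$. Boldface letters denote questions and answers of $G^n$.

[Realizing Bob's operators]: Let $L$ be a level-$k$ pseudo-state for $G^n$, and put $\psi=[1]$ and $\psi_{\mathbf{xa}}=[P_{\mathbf{xa}}]$. For fixed $\mathbf x$, the vectors $\psi_{\mathbf{xa}}$ are orthogonal and sum to $\psi$.

Let $q$ range over the span of the words in $\mathfrak A_k$ with at most $k-1$ factors $Q$. For fixed $\mathbf y$, the subspaces $\{[Q_{\mathbf{yb}}q]\}$ are orthogonal for distinct $\mathbf b$. Let $T_{\mathbf{yb}}$ be the projections onto them, with one projection enlarged so that they sum to $I$. Since $[q]=\sum_{\mathbf b}[Q_{\mathbf{yb}}q]$, we have $T_{\mathbf{yb}}[q]=[Q_{\mathbf{yb}}q]$.

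Consequently $\langle\psi_{\mathbf{xa}},T_{\mathbf{yb}}\psi_{\mathbf{xa}}\rangle=p(\mathbf a,\mathbf b|\mathbf x,\mathbf y)$. Also, for every $t$ with $k$ slots,
$$
\langle\psi_{\mathbf{xa}},t(T)\psi_{\mathbf{xa}}\rangle=L\big(P_{\mathbf{xa}}\,t(Q)\big)=\langle\psi_{\mathbf{xa}},t(T)\psi\rangle. \tag{8}
$$

[The polynomial]: Let $U_{xa}=\sum_y\mu(x,y)\mathbf 1_y^{\otimes k}$, so that $\|U\|\le1$. Put $Z(\zeta)=(1-\delta)U+\delta(W+\zeta g)$ and
$$
F(\zeta)=\sum_{\mathbf x,\mathbf a}\big\langle\psi_{\mathbf{xa}},\big(Z(\zeta)_{x_1a_1}\boxtimes\cdots\boxtimes Z(\zeta)_{x_na_n}\big)(T)\,\psi_{\mathbf{xa}}\big\rangle .
$$
With $z=\delta\zeta/(1-\delta)$, we have
$$
Z(\zeta)_{xa}=\sum_y\mu(x,y)\Big[\delta f_{xa}^{\otimes k}+(1-\delta)\big(\mathbf 1_y^{\otimes k}+z\,d_{xy}\big)\Big].
$$
Draw $(\mathbf x,\mathbf y)$ from $\mu^n$, and let $S\subseteq[n]$ contain each coordinate independently with probability $\delta$. Then
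$$
F(\zeta)=\mathbb E\sum_{\mathbf a}\langle\psi_{\mathbf{xa}},D\psi_{\mathbf{xa}}\rangle,\qquad D=(t_1\boxtimes\cdots\boxtimes t_n)(T), \tag{9}
$$
where $t_i=f_{x_ia_i}^{\otimes k}$ for $i\in S$, and $t_i=\mathbf 1_{y_i}^{\otimes k}+z\,d_{x_iy_i}$ for $i\notin S$.

[Lower bounding $F(0)$]: At $\zeta=0$, all slots carry the same letter, whose coefficients are nonnegative. Thus $D=\Lambda^k$ for a positive operator $\Lambda$. Since $\sum_{\mathbf a}\|\psi_{\mathbf{xa}}\|^2=1$, Jensen's inequality for the averaged spectral measures gives
$$
F(0)\ge\Big(\mathbb E\sum_{\mathbf a}\langle\psi_{\mathbf{xa}},\Lambda\psi_{\mathbf{xa}}\rangle\Big)^k=\Big(\mathbb E\prod_{i=1}^n\big(1+\delta\lambda(V_i-v)\big)\Big)^k .
$$
Here $V_i$ indicates a win in coordinate $i$, and the last expectation is over $\mu^n$ and the correlation $p$. We have $\log(1+s)\ge s-s^2$ for $|s|\le1/2$. So the product is at least $e^{-\delta^2n}$ when $\sum_iV_i\ge vn$, and it is always positive. Writing $\pi$ for the probability in the theorem, we obtain
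$$
F(0)\ge\pi^ke^{-k\delta^2n}. \tag{10}
$$

[Upper bounding $F$ near $1$]: Lemma 2.2 gives
$$
|F(\zeta)|\le\sum_{\mathbf x}\prod_i\max_aN\big(Z(\zeta)_{x_ia}\big)=\|Z(\zeta)\|^n .
$$
If $|\zeta-1|\le\rho$, then $\|W+\zeta g\|\le1-\gamma$, and so
$$
|F(\zeta)|\le(1-\delta\gamma)^n\le e^{-\gamma\delta n}. \tag{11}
$$

[Upper bounding $F$ on a large disc]: Fix $S$. The operator $D$ depends on $\mathbf a$ only through $\mathbf a_S$. Let $\psi_{\mathbf x,\mathbf a_S}$ be the sum of the $\psi_{\mathbf{xa}}$ over the remaining answers. By (8) and the Cauchy–Schwarz inequality, the expectation in (9), conditioned on $S$, has modulus
$$
\Big|\mathbb E\sum_{\mathbf a_S}\langle\psi_{\mathbf x,\mathbf a_S},D\psi\rangle\Big|\le\Big(\sum_{\mathbf a_S}\mathbb E\|D\psi\|^2\Big)^{1/2}.
$$
Expand $D=\sum_{I\subseteq[n]\setminus S}z^{|I|}D_I$, where $D_I$ uses $d_{x_iy_i}$ in the coordinates of $I$. Condition on $\mathbf y$ and $\mathbf x_S$. The remaining $x_i$ are independent, and each $d_{x_iy_i}$ has mean zero by (1). Since $\psi$ does not depend on $\mathbf x$, it follows that $\mathbb E\langle D_I\psi,D_{I'}\psi\rangle=0$ for $I\ne I'$.

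Lemma 2.2 gives $\|D_I\|\le2^{k|S|}M^{|I|}$. Therefore
$$
\mathbb E\|D\psi\|^2\le4^{k|S|}\big(1+M^2|z|^2\big)^{n-|S|}.
$$
Averaging over $S$ yields
$$
|F(\zeta)|\le\Big(\delta\,2^k\sqrt{|A|}+(1-\delta)\sqrt{1+M^2|z|^2}\Big)^n .
$$
If $|\zeta-1|\le\delta^{-1/2}$, then $|z|\le4\sqrt\delta$. On this disc we conclude that
$$
|F(\zeta)|\le e^{C\delta n},\qquad C:=2^k\sqrt{|A|}+8M^2. \tag{12}
$$

[Interpolation]: Apply the three-circles theorem with centre $1$ and radii $\rho<1<\delta^{-1/2}$. The middle circle passes through $0$, so (11) and (12) give
$$
|F(0)|\le\exp\Big(-\big((1-\theta)\gamma-\theta C\big)\delta n\Big),\qquad\theta=\frac{\log(1/\rho)}{\log(\delta^{-1/2}/\rho)} .
$$
The constants $\gamma,\rho,C$ do not depend on $\delta$, and $\theta\to0$ as $\delta\to0$. Fix $\delta\le\gamma/(4k)$ small enough that $(1-\theta)\gamma-\theta C\ge\gamma/2$. Together with (10), this gives
$$
\pi\le\exp\Big(-\frac{\gamma\delta n}{2k}+\delta^2n\Big)\le\exp\Big(-\frac{\gamma\delta}{4k}\,n\Big).\qquad∎
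$$

**Corollary 4.2.** *If $\omega_{\rm co}(G)<1$, there exist $k$ and $c>0$ such that, for every $n$,*
$$
e^{-cn}-\sum_{\mathbf x,\mathbf y,\mathbf a,\mathbf b}\ \prod_{i=1}^n\mu(x_i,y_i)V(x_i,y_i,a_i,b_i)\ P_{\mathbf{xa}}Q_{\mathbf{yb}}
$$
*is a sum of Hermitian squares $q^*q$ with $q\in\mathfrak A_k$.*

*Proof.* The algebra $\mathfrak A$ is a group algebra, as recalled in Section 5. Its canonical trace has the identity as its moment matrix, so the program defining $\omega_k(G^n)$ is strictly feasible. The dual SOS program therefore attains the same value, and Theorem 4.1 applies. ∎

## 5 Failure at Equal Levels

One might hope that any level which rules out a perfect strategy for $G$ also works in Theorem 4.1. We show that this is false at every level.

**Theorem 5.1.** *For every $k\ge1$ there is a game $G_k$, with independent uniform questions, $16k^2$ questions per player and at most $8$ answers, such that*
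$$
\omega_k(G_k)<1\qquad\text{and}\qquad\omega_k(G_k^n)\ge\tfrac14\quad\text{for all }n .
$$

We allow answer sets to depend on the question. Duplicating answers restores a common answer set without changing any value.

The proof isolates the top-degree entries of the moment matrix. We show that they can always be filled in at a cost that does not depend on the size of the game. We then construct a game whose only obstruction lies in those entries.

Identify each answer set with a finite abelian group, and let $\Gamma_x$ be the dual group at the question $x$. A character $\chi\in\Gamma_x$ corresponds to the unitary $\sum_a\chi(a)P_{xa}$, and similarly for Bob. In this way $\mathfrak A$ is the group algebra of
$$
\Gamma=\big(\ast_x\Gamma_x\big)\times\big(\ast_y\Gamma_y\big).
$$
Let $|u|$ be the length of a reduced word. The set $\mathcal B=\{(u,w)\in\Gamma:|u|,|w|\le k\}$ is a basis of $\mathfrak A_k$.

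Call $g=(u,w)$ *top* if $|u|=|w|=k$. In that case let $x(g)$ and $y(g)$ be the questions of the leftmost letters of $u$ and $w$. Call $g,h\in\mathcal B$ *far* if both are top, $x(g)\ne x(h)$, and $y(g)\ne y(h)$. This happens exactly when both components of $g^{-1}h$ have length $2k$. A *clique* is a subset of $\mathcal B$ with no far pair.

A *partial pseudo-state* is a function $\phi$ on the elements $g^{-1}h$ with $g,h\in\mathcal B$ not far, such that $\phi(1)=1$ and $(\phi(g^{-1}h))_{g,h}$ is positive semidefinite (PSD) on every clique. Each $\Gamma_x\times\Gamma_y$ is a clique, so $\phi$ defines a correlation.

**Lemma 5.2** (Completion). *If a partial pseudo-state has correlation $p$, then some level-$k$ pseudo-state has correlation $p'\ge p/4$ entrywise.*

*Proof.* We damp by word length, in the manner of Haagerup [Haa79]. For $g=(u,w)$ and $h=(u',w')$, put
$$
\Theta(g,h)=2^{-|u^{-1}u'|-|w^{-1}w'|}.
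$$
We will construct a PSD matrix on $\mathcal B$ that equals $\Theta(g,h)\phi(g^{-1}h)$ on all pairs that are not far. This defines a pseudo-state, because an element whose components both have length $2k$ has a unique factorization $g^{-1}h$ with $g,h\in\mathcal B$. In the resulting correlation, each player independently keeps the answer from $p$ with probability $1/2$ and otherwise answers uniformly. Hence $p'\ge p/4$.

Let $\mathcal B_0$ be the set of elements that are not top. Adjoining it to a clique gives a clique. Let $M_0$ be the matrix of $\phi$ on $\mathcal B_0$, with pseudo-inverse $M_0^+$, and put
$$
m_g=\big(\phi(g_0^{-1}g)\big)_{g_0\in\mathcal B_0},\qquad K(g,h)=m_g^*M_0^+m_h .
$$
The matrix $K$ is PSD. On pairs that are not far, put $D(g,h)=\phi(g^{-1}h)-K(g,h)$, and set $D=0$ on far pairs. By Schur complements, $D$ is supported on pairs of top elements and is PSD on every clique. It suffices to show that the entrywise products $\Theta\circ K$ and $\Theta\circ D$ are PSD.

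Encode a reduced word $\chi_1\chi_2\cdots$, with $\chi_i\in\Gamma_{x_i}$, as the sequence $(x_1,\chi_1,x_2,\chi_2,\dots)$. Let $\kappa(u,u')$ be the length of the longest common prefix of two encodings. Then
$$
|u^{-1}u'|=|u|+|u'|-\kappa,\qquad 2^{\kappa}=1+\sum_{l\ge1}2^{l-1}\mathbf 1[\kappa\ge l].
$$
Each indicator is a PSD kernel. Hence $\Theta$ is PSD, and so is $\Theta\circ K$.

On top elements, the same identity gives $\Theta=2^{-4k}(1+J+\Delta)(1+J'+\Delta')$, with entrywise products. Here $J$ and $J'$ are the indicators of $x(g)=x(h)$ and $y(g)=y(h)$. The kernels $\Delta$ and $\Delta'$ are PSD and are supported where $J=1$ and $J'=1$, respectively. On far pairs $\Theta=2^{-4k}$, and their indicator is $(1-J)(1-J')$. Subtracting it, we obtain
$$
2^{4k}\,\Theta\cdot\mathbf 1[\text{not far}]=2J+2J'+\Delta(1+J'+\Delta')+(1+J)\Delta' .
$$
Each of the four terms is PSD and block diagonal, with blocks that are cliques. Its entrywise product with $D$ is therefore PSD. ∎

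**Lemma 5.3.** *If $G$ has a partial pseudo-state with correlation $p$, then $G^n$ has one with correlation $p^{\otimes n}$.*

*Proof.* The projections $\Gamma_{\mathbf x}=\prod_i\Gamma_{x_i}\to\Gamma_{x_i}$ induce homomorphisms $\pi_i$ from the group of $G^n$ to that of $G$. They do not increase the length of either component, so they map cliques to cliques. By the Schur product theorem, $g\mapsto\prod_i\phi(\pi_i g)$ is a partial pseudo-state. ∎

**The game.** We use a parity game on a planar graph, as in [Ark12]. Put $m=8k$, and consider the cylindrical grid on $\mathbb Z_m\times\{1,\dots,2k\}$. Its *ring* edges $r_{t,j}$ join $(t,j)$ to $(t+1,j)$, and its *column* edges $c_{t,j}$ join $(t,j)$ to $(t,j+1)$. Fix signs $\sigma_x$ on the vertices with $\prod_x\sigma_x=-1$.

In $G_k$, each player receives an independent uniform vertex $x$. The player assigns signs to the set $E(x)$ of incident edges, with product $\sigma_x$. The players win if they agree on every edge that both have labelled.

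For $S\subseteq E(x)$, put $U_x(S)=\sum_a\big(\prod_{e\in S}a_e\big)P_{xa}$, and define $U'_x(S)$ likewise for Bob. Then
$$
U_x(S)U_x(S')=U_x(S\triangle S'),\qquad U_x(E(x))=\sigma_x .
$$
Choosing a reference answer at each vertex makes the answers a group, and the $U_x(S)$ are the elements of $\Gamma_x$ up to sign.

**Proposition 5.4.** *The game $G_k$ has a partial pseudo-state that wins with probability one.*

*Proof.* We adapt Grigoriev's construction for parity constraints [Gri01]. Call a product $q$ of unitaries $U_x(S)$ and $U'_x(S)$ *short* if the set $O$ of vertices indexing its factors has fewer than $4k$ elements. Let $\partial q$ be the symmetric difference of its sets $S$. Every edge of $\partial q$ meets $O$.

One of the $2k$ rings contains at most one vertex of $O$. Hence all columns disjoint from $O$ lie in one component of the grid with $O$ removed. If $\partial q$ is the edge boundary of a vertex set, then exactly one of that set and its complement avoids all these columns. Call it $I(q)$, and put
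$$
\phi(q)=\prod_{x\in I(q)}\sigma_x .
$$
If $\partial q$ is not an edge boundary, put $\phi(q)=0$.

Any two sets of fewer than $4k$ vertices miss a common column. So $I(q)$ depends only on $\partial q$, and $\phi$ is unchanged by merging adjacent factors, deleting trivial factors, or commuting Alice's factors past Bob's. Complementing $S$ in a factor at $x$ toggles $x$ in $I(q)$, and so multiplies $\phi(q)$ by $\sigma_x$. Thus $\phi$ respects reduction of words. It is well defined on group elements of total length below $4k$, and $\phi(1)=1$.

Write each $g$ in a clique as $\pm q_g$, with one factor per letter. For $g,h$ in the clique, $q_g^*q_h$ is short, since it either has fewer than $4k$ factors or repeats a vertex. Declare $g$ and $h$ equivalent if $\partial q_g\triangle\partial q_h$ is an edge boundary. For equivalent $g,h,l$, the set
$$
I(q_g^*q_h)\,\triangle\,I(q_h^*q_l)\,\triangle\,I(q_g^*q_l)
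$$
has empty boundary. It avoids a column, because at most $6k<m$ vertices are involved, so it is empty. The matrix $(\phi(q_g^*q_h))$ is therefore block diagonal with blocks $(\varepsilon_g\varepsilon_h)$ for signs $\varepsilon_g$, and it is PSD.

Finally, $\phi(U_x(\{e\})U'_y(\{e\}))=1$ for every common edge $e$, so the players always agree. ∎

**Proposition 5.5.** *We have $\omega_k(G_k)<1$.*

*Proof.* Suppose that a level-$k$ pseudo-state $L$ wins with probability one. Then
$$
[U_x(S)]=[U'_y(S)]\quad\text{whenever }S\subseteq E(x)\cap E(y). \tag{13}
$$
Such equalities are *left invariant*: if $g\in\pm\Gamma$ and $q,q',gq,gq'\in\pm\mathcal B$, then $[q]=[q']$ implies $[gq]=[gq']$. Indeed, all four vectors have norm one, and both inner products equal $L(q^*q')$.

For a string $\mathbf w=((x_1,S_1),\dots,(x_\ell,S_\ell))$ and an index $i$ with $i\le k$ and $\ell-i\le k$, put
$$
[\mathbf w]_i=\big[U_{x_1}(S_1)\cdots U_{x_i}(S_i)\ U'_{x_\ell}(S_\ell)\cdots U'_{x_{i+1}}(S_{i+1})\big].
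$$
Consider two moves that change $\mathbf w$ into a string $\mathbf w'$.

- (M1) Replace $S_j,S_{j+1}$ by $S_j\triangle R,\ S_{j+1}\triangle R$, where $R\subseteq E(x_j)\cap E(x_{j+1})$.
- (M2) Replace $x_j$ by a vertex $x'$ with $S_j\subseteq E(x')$, possibly $x'=x_j$.

By (13) and left invariance, (M1) gives $[\mathbf w]_j=[\mathbf w']_j$ and (M2) gives $[\mathbf w]_j=[\mathbf w']_{j-1}$, whenever these vectors are defined.

For strings of length $k$, every index is allowed. So $[\mathbf w]_i$ does not depend on $i$, and both moves preserve it. For strings of length $2k$, a move within one half preserves the vector of that half. By left invariance it also preserves $[\mathbf w]_k$. The only other move is (M1) with $j=k$, which preserves $[\mathbf w]_k$ directly.

Now let $\mathbf w_t$ be the string with entries $((t,j),\{r_{t-1,j}\})$ for $j=1,\dots,2k$. Apply (M1) with $R=\{c_{t,j}\}$ for each $j<2k$. The $j$-th set becomes the complement of $\{r_{t,j}\}$ in $E((t,j))$, and we may replace it by $\{r_{t,j}\}$ at the cost of the sign $\sigma_{(t,j)}$. Then apply (M2) to move each entry to $(t+1,j)$. This shows that
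$$
[\mathbf w_t]_k=\Big(\prod_j\sigma_{(t,j)}\Big)[\mathbf w_{t+1}]_k .
$$
Going once around the cylinder gives $[\mathbf w_0]_k=-[\mathbf w_0]_k$, which is impossible for a unit vector. The maximum defining $\omega_k$ is attained, so $\omega_k(G_k)<1$. ∎

*Proof of Theorem 5.1.* Proposition 5.5 is the first assertion. By Proposition 5.4 and Lemma 5.3, the game $G_k^n$ has a partial pseudo-state that always wins. Lemma 5.2 then gives $\omega_k(G_k^n)\ge1/4$. ∎

## 6 Conclusions and Future Directions

We have shown that parallel repetition holds in the NPA hierarchy once the level is raised by an amount that depends only on the base game, and that it can fail if the level is not raised. The almost quantum set thus lacks a property shared by the classical, quantum and no-signalling sets of two-party correlations.

Two questions remain. The first is quantitative. Lemma 3.2 is proved by compactness, and we do not know whether the level and the rate in Theorem 4.1 can be bounded independently of the question sets, given a level $k_0$ and a gap $1-\omega_{k_0}(G)>0$. The second concerns the levels defined by total word length. There a top-degree moment occurs in several entries of the moment matrix, so Lemma 5.2 does not apply, and we have not determined whether repetition fails at equal levels.
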